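\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cliff}{\mathrm{Cliff}}
\newcommand{\pf}{\medskip\centerline{\bf Proof:}\medskip}

\begin{document}

\title{Rank one directions in the Lagrangian Grassmannian and the infinitesimal Schottky problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study submanifolds of the Lagrangian Grassmannian whose conormal spaces consist of the quadrics through a projective curve. The period loci of Jacobians, of hyperelliptic Jacobians and of Prym varieties are of this kind. We show that this first order property characterises them. For $g\geq 7$, a submanifold whose conormal spaces are the quadrics through canonical curves of Clifford index at least three is either linear, or locally $Sp(2g,\C)$-equivalent to the Jacobian locus. The bound on $g$ is sharp. An algebraic subvariety of $\mathcal A_g$ with this property is a Hecke translate of the Jacobian locus. Similar characterisations are obtained for the hyperelliptic locus in $\mathcal A_n$, $n\geq4$, and the Prym locus in $\mathcal A_n$, $n\geq 10$. The proof rests on the geometric form of the method of hydrodynamic reductions.
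\end{abstract}

\section{Introduction}

We consider holomorphic systems of equations
$$
G_1(U)=\dots=G_k(U)=0
$$
for a complex symmetric $n\times n$ matrix $U$. Such a system defines a submanifold $M$ of the Lagrangian Grassmannian $\Lambda$, on which $Sp(2n,\C)$ acts by fractional linear transformations. The conormal space of $M$ at a point is spanned by the quadrics
$$
\sum_{i\le j}\frac{\partial G_a}{\partial U_{ij}}\,\xi_i\xi_j, \qquad a=1,\dots,k,
$$
in $\PP^{n-1}$. Their common zeros are the vectors $\xi$ for which the rank one matrix $\xi^2=(\xi_i\xi_j)$ is tangent to $M$. Our subject is the case where the conormal space is the space $I_2(C)$ of all quadrics through a curve $C$. The simplest example is the linear space $I_2(C)^\perp$, with $C$ fixed. The classical examples are period loci, taken at a generic point \cite{CGGH,OS,Beauville}:
\begin{center}
\begin{tabular}{llll}
locus & $n$ & $\dim M$ & curve\\ \hline
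Jacobians of genus $g$ & $g$ & $3g-3$ & canonical\\
hyperelliptic Jacobians of genus $g$ & $g$ & $2g-1$ & rational normal\\
Pryms of \'etale covers of genus $g$ curves & $g-1$ & $3g-3$ & Prym-canonical
\end{tabular}
\end{center}

The Schottky problem asks for a characterisation of these loci. Its principal solutions use the theta function: through the KP equation \cite{Shiota}, through multisecants of the Kummer variety \cite{Krichever,GK} or, up to extra components, through singularities of the theta divisor \cite{AM} and identities between theta constants \cite{FGS}. Carlson, Green, Griffiths and Harris \cite{CGGH} proposed to work with the derivative of the period map instead. For curves, their infinitesimal Schottky relations are the quadrics $I_2(C)$, from which a generic curve can be recovered. We take up the converse question, and call it the {\it infinitesimal Schottky problem: must a family of abelian varieties which has the infinitesimal relations of Jacobians at every point come from curves?} In higher weight, Griffiths transversality can force rigidity \cite{CD}, but in weight one it imposes no condition.

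As far as we know, this question has been open, and a characterisation of a period locus of curves by local differential geometry has been available in genus three only. It originates in the paper of Ferapontov, Hadjikos and Khusnutdinova \cite{FHK}. They viewed a PDE $G({\rm Hess}\,u)=0$ in three variables as a hypersurface of $\Lambda$, and its hydrodynamic reductions as submanifolds carrying a coordinate net of rank one directions. In dimension two these are called bisecant surfaces, and they always exist. Existence in dimension three amounts to a third order system for $G$, on whose solutions $Sp(6)$ has an open orbit. Smith \cite{Smith} classified the solutions by the root type of a binary octic. Cl\'ery and Ferapontov \cite{CF} identified the open orbit with the genus three hyperelliptic divisor. The following example shows why the idea of \cite{FHK} is relevant in any genus.

\medskip
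{\bf Example.} Take a curve of genus $g$ with a meromorphic function which has simple branch points $R^1,\dots,R^N$, and let $U$ be its period matrix. Let $\xi_i$ and $B_{ij}$ be the suitably normalised values, at the ramification points, of the vector of holomorphic differentials and of the Bergman bidifferential. With $\partial_i=\partial/\partial R^i$, the Rauch formulas \cite{Rauch,KK} read
\begin{equation}
\partial_iU=\xi_i^2,\qquad \partial_j\xi_i=B_{ij}\xi_j,\qquad \partial_kB_{ij}=B_{ik}B_{kj}
\label{Rauch}
\end{equation}
for distinct $i,j,k$. Thus the Jacobian locus carries coordinate nets of rank one directions, and (\ref{Rauch}) plays the role of the Gibbons--Tsarev system \cite{GT}. Our plan is to recover (\ref{Rauch}) from the tangent spaces alone, and then to integrate it.

\medskip
\noindent{\bf Definition.} {\it A curve structure on a connected submanifold $M\subset\Lambda$ of positive codimension is a holomorphic family of smooth connected curves $C_x\subset\PP^{n-1}$, $x\in M$, spanning $\PP^{n-1}$, linearly and quadratically normal, such that the conormal space of $M$ at $x$ is $I_2(C_x)$. It satisfies the bisecant condition if
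\begin{equation}
\xi\wedge\xi'\wedge\eta\wedge\partial_{\eta^2}\xi=0
\label{bis}
\end{equation}
for all local sections $\xi(x),\eta(x)$ of the cones over $C_x$. Here $\xi,\xi'$ span the tangent plane of the cone at $\xi$, and $\partial_{\eta^2}$ is the derivative along the vector $\eta^2\in T_xM$.}

\medskip
Condition (\ref{bis}) is necessary for the existence of bisecant surfaces. Indeed, $\partial_1U=\xi^2$ and $\partial_2U=\eta^2$ imply $\xi\,\partial_2\xi=\eta\,\partial_1\eta$, so that $\partial_2\xi$ is a multiple of $\eta$. Our first result (Theorem 3 of Sect. 3) solves the local form of the problem:

\begin{itemize}
\item {\bf A submanifold of $\Lambda$ whose conormal spaces are the quadrics through canonical curves of Clifford index at least three is either linear, or locally $Sp(2g,\C)$-equivalent to the Jacobian locus.}
\end{itemize}

\noindent This applies to every $g\geq7$. For $g=4,5,6$ no such first order statement is true, but the conclusion holds once (\ref{bis}) is imposed.

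For algebraic subvarieties of the moduli space $\mathcal A_n$ of principally polarised abelian varieties, the linear case disappears and the equivalence becomes rational. By a Hecke translate of $Y\subset \mathcal A_n$ we mean the image in $\mathcal A_n$ of $\gamma\tilde Y$, where $\tilde Y$ is a component of the preimage of $Y$ in the Siegel space and $\gamma\in GSp(2n,\Q)^+$. Theorem 5 of Sect. 4 gives:

\begin{itemize}
\item {\bf An irreducible algebraic subvariety of $\mathcal A_n$ whose generic conormal space consists of the quadrics through a canonical curve of Clifford index at least three, or a Prym-canonical curve of Clifford index at least five, is a Hecke translate of the Jacobian locus or of the Prym locus, respectively.}
\item {\bf For $n\geq 4$, an irreducible algebraic subvariety of $\mathcal A_n$ whose rank one tangent directions contain an irreducible curve spanning $\PP^{n-1}$ has dimension at least $2n-1$. Equality holds exactly for the Hecke translates of the hyperelliptic locus.}
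\end{itemize}

\noindent Hecke translates cannot be excluded, because they have the same local geometry as the original locus.

Some ingredients of the proof have known counterparts. For the Jacobian locus itself, the second fundamental form was expressed through a bidifferential with a double pole by Colombo, Pirola and Tortora \cite{CPT} and by Colombo, Frediani and Ghigi \cite{CFG}. Here such a kernel is constructed on an unknown submanifold. Gibbons--Tsarev systems attached to moduli of curves were studied by Odesskii \cite{Odesskii}, and the relation between reductions and nets was developed in general by Calderbank \cite{Calderbank}.

Sect. 2 contains the local analysis of curve structures with the bisecant condition. In Sect. 3 we show that this condition is usually automatic, and go through the examples. Algebraic families are treated in Sect. 4.

\section{Derivation and integration of the structure equations: proof of Theorem 1}

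Let $\Lambda$ be the Grassmannian of Lagrangian planes in a $2n$-dimensional complex symplectic space $(H,\Omega)$. For $x\in\Lambda$ we write $F_x$ for the plane itself, and $V_x=H/F_x=F_x^*$. Then $T_x\Lambda=S^2V_x$, and the curves $C_x$ lie in $\PP(V_x)$. For an abelian variety $A$ one has $H=H^1(A,\C)$, $F=H^{1,0}$ and $V={\rm Lie}\,A$. A chart is given by a splitting
$$
H=V^*\oplus V,\qquad \Omega\big((s,r),(\tilde s,\tilde r)\big)=s(\tilde r)-\tilde s(r),\qquad F_U=\{(s,Us):\ s\in V^*\}.
$$
We call $0\oplus V$ the plane at infinity, and identify $V_x$ with $V$ by $(s,r)\mapsto r-Us$. The matrix $\eta^2$ sends $s$ to $s(\eta)\eta$.

Given a curve structure, let $L=\mathcal O_{C_x}(1)$, let $K$ be the canonical bundle of $C_x$, and let $\Gamma\to M$ be the bundle of punctured cones $\Gamma_x\subset V_x$ over the curves. By definition $V^*_x=H^0(L)$, and $T_xM=H^0(L^2)^*$ is spanned by the vectors $\xi^2$, $\xi\in\Gamma_x$. The points of $C_x$ under $\xi$ and $\eta$ are denoted by $p$ and $q$.

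For a double cover $\tilde C\to C$, a superscript minus denotes the anti-invariant part of cohomology. The {\it Prym locus} of a given topological type of covers consists of the planes $H^{1,0}(\tilde C)^-\subset H^1(\tilde C,\C)^-$. The trivial cover gives the Jacobian locus, and $C=\PP^1$ gives the hyperelliptic locus. An object is called canonical if it does not depend on the chart.

\begin{theorem}
Let $n\geq 4$, and let $M$ carry a curve structure with the bisecant condition. There is a canonical section $\rho_x\in H^0(C_x,L^2\otimes K^{-2})$, holomorphic in $x$, and one of the following holds on the whole of $M$.

\noindent{\bf (a)} $\rho=0$. Then there is a canonical Lagrangian plane $\ell\subset H$, independent of $x$. In the chart with $\ell$ at infinity, $C_x$ is constant and $M$ is an open subset of an affine subspace.

\noindent{\bf (b)} $\rho_x$ has only simple zeros, possibly none. Let $\tilde C_x\to C_x$ be the cover $y^2=\rho_x$. Then there is a canonical, locally constant, conformally symplectic isomorphism $\Phi:H\to H^1(\tilde C_x,\C)^-$ with $\Phi(F_x)=H^{1,0}(\tilde C_x)^-$. Locally, it maps $M$ onto an open piece of the Prym locus.

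\noindent{\bf (c)} $\rho_x\neq0$ has multiple zeros. Then each of them determines a canonical, locally constant line in $H$.
\end{theorem}

\pf

\noindent{\bf (1) The kernel.} The class of $\partial_{\eta^2}\xi$ modulo $\langle\xi,\xi'\rangle$ depends only on the values of $\xi$ and $\eta$ at $x$. If $q$ is not on the tangent line at $p$, condition (\ref{bis}) defines a function $B$ by
\begin{equation}
\partial_{\eta^2}\xi\equiv B(\xi,\eta)\,\eta \mod \langle\xi,\xi'\rangle.
\label{B}
\end{equation}
It is homogeneous of degree one in each argument.

A generic tangent line to a smooth non-planar complex projective curve does not meet the curve again \cite{Kaji}. So the excluded pairs $(p,q)$ form the diagonal $\Delta$ and a finite set. Let $\xi(z)$ be a local parametrisation of the curve. Modulo $\langle\xi(z),\xi'(z)\rangle$ we have $\xi(w)\equiv\frac12(w-z)^2\xi''(z)+\dots$, so $B$ has at most a double pole at a generic point of $\Delta$. By the Hartogs theorem, $B$ is a holomorphic section of $(L\boxtimes L)(2\Delta)$, depending holomorphically on $x$.

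The vector fields $\xi^2$ and $\eta^2$ are tangent to $M$, and hence so is
\begin{equation}
[\xi^2,\eta^2]=2\eta\,\partial_{\xi^2}\eta-2\xi\,\partial_{\eta^2}\xi.
\label{bracket}
\end{equation}
Since $\xi\xi'$ and $\eta\eta'$ lie in $T_xM$, we get $\big(B(\eta,\xi)-B(\xi,\eta)\big)\xi\eta\in T_xM$. A non-zero quadric $Q\in I_2(C_x)$ has $Q(\xi,\eta)\neq0$ for generic $\xi,\eta$, because the curve spans $V$. Thus $B$ is symmetric. Consequently
\begin{equation}
B(\xi(z),\xi(w))=\frac{\rho(z)+\rho(w)}{2(z-w)^2}+\text{holomorphic terms},
\label{pole}
\end{equation}
where $\rho$ is a section of $(L\boxtimes L)(2\Delta)|_\Delta=L^2\otimes K^{-2}$.

Now change the chart. Any Lagrangian plane transversal to $F_U$ has the form
\begin{equation}
\{(-St,\ t-USt):\ t\in V\}
\label{plane}
\end{equation}
with a symmetric $S:V\to V^*$. A fixed vector $(s,r)$ of this plane has the image $t=r-Us$ in $V$, and $\partial_{\eta^2}t=-s(\eta)\eta=S(t,\eta)\eta$. So, when (\ref{plane}) is taken as the new plane at infinity, $\partial_{\eta^2}\xi$ is replaced by $\partial_{\eta^2}\xi-S(\xi,\eta)\eta$. Condition (\ref{bis}) is unchanged, and
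\begin{equation}
B\mapsto B-S.
\label{change}
\end{equation}
In particular, $\rho$ is canonical.

\medskip
\noindent{\bf (2) The Gibbons--Tsarev equation.} For a local section $\eta$ of $\Gamma$, define a vector field $D_\eta$, regular for $p\neq q$, by
$$
D_\eta U=\eta^2,\qquad D_\eta\xi=B(\xi,\eta)\,\eta.
$$
By (\ref{B}) it is tangent to $\Gamma$. It acts on functions of two points of the same cone by moving both points. We claim that
\begin{equation}
D_\zeta B(\xi,\eta)=B(\xi,\zeta)B(\zeta,\eta).
\label{GT}
\end{equation}

Fix $x$ and generic $\xi,\eta,\zeta\in\Gamma_x$. Extend $\eta$ and $\zeta$ to sections which satisfy, at the point $x$,
$$
\partial_{\zeta^2}\eta=B(\eta,\zeta)\zeta,\qquad \partial_{\eta^2}\zeta=B(\zeta,\eta)\eta.
$$
This is possible since $D_\zeta$ and $D_\eta$ are tangent to $\Gamma$. By (\ref{bracket}) and the symmetry of $B$, the bracket $[\eta^2,\zeta^2]$ vanishes at $x$. So $[D_\eta,D_\zeta]$ is tangent to the fibre $\Gamma_x$, which means that the vector
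\begin{align*}
[D_\eta,D_\zeta]\,\xi={}&\big(D_\eta B(\xi,\zeta)-B(\xi,\eta)B(\eta,\zeta)\big)\,\zeta\\
&-\big(D_\zeta B(\xi,\eta)-B(\xi,\zeta)B(\zeta,\eta)\big)\,\eta
\end{align*}
lies in $\langle\xi,\xi'\rangle$. As $n\geq4$, the vectors $\xi,\xi',\eta,\zeta$ are independent. Both coefficients therefore vanish. This proves (\ref{GT}) as an identity between meromorphic functions.

\medskip
\noindent{\bf (3) Transport of $\rho$.} Parametrise $\Gamma$ locally by $c\,\xi(x,z)$, $c\in\C^*$. Then $D_\eta=\partial_{\eta^2}+\kappa\,\partial_z+\kappa_0\,c\,\partial_c$, where
\begin{equation}
\partial_{\eta^2}\xi+\kappa\xi'+\kappa_0\xi=B(\xi,\eta)\eta.
\label{kappa}
\end{equation}
Here $\partial_{\eta^2}$ is taken at fixed $z$, and $\kappa,\kappa_0$ are holomorphic away from $q$. Apply (\ref{GT}) to $D_\eta B(\xi(z),\xi(w))$. The right hand side has no pole at $z=w$. The coefficient of $(z-w)^{-2}$ on the left gives
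\begin{equation}
\partial_{\eta^2}\rho+\kappa\rho'+2(\kappa_0-\kappa')\rho=0.
\label{transport}
\end{equation}
This equation is linear and homogeneous. So the flow of $D_\eta$, which maps fibres to fibres, preserves the order of vanishing of $\rho$ along the fibre.

Given $p\in C_x$, choose sections $\eta_i$ away from $p$ whose squares form a basis of $T_xM$. Compositions of the flows of the $D_{\eta_i}$ carry a neighbourhood of $p$ in $C_x$, with the cone over it, to open pieces of all nearby curves. It follows that either $\rho$ vanishes identically, or its zeros are locally holomorphic sections of constant multiplicity. In the latter case these sections are preserved by every $D_\eta$, wherever it is regular. Hence exactly one of the cases (a), (b), (c) occurs on $M$.

\medskip
\noindent{\bf (4) Cases (a) and (c).} Let $\Gamma^0\subset\Gamma$ be the set of vectors over points where $\rho$ vanishes to order at least two. In case (a), $\Gamma^0=\Gamma$. For $\xi\in\Gamma^0$, formula (\ref{pole}) shows that $b=B(\xi,\cdot)$ is a holomorphic section of $L$, that is, an element of $V^*$. Put
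$$
e(\xi)=(0,\xi)-(b,Ub)\in H.
$$
This vector projects to $\xi\in V_x$, so it is non-zero. It is canonical. Indeed, under the change of chart, (\ref{plane}) subtracts $(S\xi,US\xi)$ from the first term, and (\ref{change}) subtracts the same vector from $(b,Ub)$.

The fields $D_\eta$ are tangent to $\Gamma^0$. For generic $\zeta\in\Gamma_x$ we have
$$
D_\eta B(\xi,\zeta)=(D_\eta b)(\zeta)+b(\eta)B(\zeta,\eta),
$$
while (\ref{GT}) says that the left hand side equals $b(\eta)B(\eta,\zeta)$. Thus $D_\eta b=0$. Moreover,
$$
D_\eta(\xi-Ub)=b(\eta)\eta-\eta^2b=0.
$$
So $e$ is constant along all the flows used in step (3). In case (c), the line spanned by $e(\xi)$ over a multiple zero is therefore locally constant.

In case (a), $B$ is a symmetric bilinear form on $V$, and $e$ is linear on each fibre. The irreducible cones $e(\Gamma_x)$ for nearby $x$ share an open piece, so they coincide. Their span $\ell$ is the Lagrangian plane (\ref{plane}) with $S=B$, which is transversal to every $F_x$. In the chart with $\ell$ at infinity, $\Gamma_x$ is identified with the constant cone $e(\Gamma_x)$. The tangent spaces of $M$ are then constant, so $M$ is open in an affine subspace.

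\medskip
\noindent{\bf (5) Case (b): the periods.} The cover $\tilde C_x$ lies in the total space of $\delta=L\otimes K^{-1}$. It carries the canonical $V_x$-valued holomorphic differential
$$
\omega=\xi(z)\,\frac{dz}{y},\qquad y^2=\rho.
$$
The map $s\mapsto s(\omega)$ is the standard identification of $V^*=H^0(K\otimes\delta)$ with $H^{1,0}(\tilde C_x)^-$. In particular, $\dim H^1(\tilde C_x,\C)^-=2n$.

Equation (\ref{transport}) reads $\partial_{\eta^2}y+\kappa y'=(\kappa'-\kappa_0)y$. Together with (\ref{kappa}) it gives
\begin{equation}
\partial_{\eta^2}\Big(\frac{\xi}{y}\Big)+\Big(\kappa\,\frac{\xi}{y}\Big)'=\frac{B(\xi,\eta)}{y}\,\eta.
\label{Lie}
\end{equation}
So the Lie derivative of $\omega$ along $D_\eta$ is $\beta_\eta\,\eta$, where $\beta_\eta=B(\xi(z),\eta)\,dz/y$ is an anti-invariant differential with poles over $q$ only.

Work over a ball in $M$. Let $a\in H_1(\tilde C_x,\mathbb Z)$, and put $\Pi_a=\oint_a\omega\in V$. Represent $a$ by a cycle which avoids the ramification points and the points over $q$. Then (\ref{Lie}) gives
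$$
\partial_{\eta^2}\Pi_a=Y_a(\eta)\,\eta,\qquad Y_a(\eta)=\oint_a\beta_\eta.
$$
The left hand side depends only on the class $a$, and is holomorphic in $\eta\in\Gamma_x$. Hence $\beta_\eta$ has no residues, and $Y_a$ is a holomorphic section of $L$. Thus $Y_a\in V^*$ and
$$
d\Pi_a=dU\,Y_a.
$$
Evaluating $d(d\Pi_a)=0$ on the pair $\xi^2,\eta^2$, we find
$$
(\partial_{\xi^2}Y_a)(\eta)\,\eta=(\partial_{\eta^2}Y_a)(\xi)\,\xi.
$$
For $p\neq q$ both sides must vanish. Since the vectors $\eta$ span $V$ and the vectors $\xi^2$ span $T_xM$, we get $dY_a=0$. Therefore $\Pi_a=A_a+UY_a$ with constant $A_a\in V$ and $Y_a\in V^*$.

Define a constant linear map $\Phi:H\to H^1(\tilde C_x,\C)^-$ by
$$
\Phi(s,r)(a)=s(A_a)+Y_a(r).
$$
By construction,
\begin{equation}
\Phi(s,Us)=[s(\omega)],\qquad \Phi(0,\eta)=[\beta_\eta].
\label{Phi}
\end{equation}
The planes $F_x$, for $x$ in any open subset of $M$, span $H$. Indeed, their span contains the derivatives $(0,\eta^2s)$, and hence $0\oplus V$. So the first formula in (\ref{Phi}) determines $\Phi$, and $\Phi$ is canonical.

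\medskip
\noindent{\bf (6) Case (b): the symplectic form.} Let $\eta=\xi(w)$, where $\rho(w)\neq0$. At each of the two points over $q$, the principal part of $\beta_\eta$ is $y(w)(z-w)^{-2}dz$, and $s(\omega)$ takes the value $s(\eta)\,dz/y(w)$. So the residue of $\beta_\eta\int s(\omega)$ at either point is $s(\eta)$. The bilinear relations give, for the intersection form,
$$
\big\langle[s(\omega)],[\beta_\eta]\big\rangle=\epsilon\,s(\eta)=\epsilon\,\Omega\big((s,Us),(0,\eta)\big),
$$
where $\epsilon=\pm4\pi i$ is fixed by the sign convention. Both $\Phi^*\langle\ ,\ \rangle$ and $\Omega$ vanish on $F_x\times F_x$. Hence the constant form $\Phi^*\langle\ ,\ \rangle-\epsilon\Omega$ has every $F_x$ in its kernel, and so it is zero. Thus $\Phi$ is a conformally symplectic isomorphism.

Finally, let $g$ be the genus of $C_x$ and $m=\deg\delta^2$ the number of branch points. The Teichm\"uller space of such covers has dimension
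$$
3g-3+m=h^0(K^2\otimes\delta^2)=h^0(L^2)=\dim M.
$$
The map from $M$ to this space is an immersion, because its composition with the period map is induced by $\Phi$. It is therefore a local biholomorphism, and the image of $M$ is open in the Prym locus. Theorem 1 is proved.

\medskip
{\bf Remark.} For $n=3$ the four vectors at the end of step (2) are dependent, and the argument for (\ref{GT}) breaks down. This agrees with the third order integrability conditions found in that case in \cite{FHK}.

\section{Examples and classification results}

We first show that the bisecant condition follows from a property of a single curve, namely:
\begin{center}
{\bf (N)} \ {\it for generic $p,q\in C$, the map $S^2H^0(L(-p-q))\to H^0(L^2(-2p-2q))$ is onto.}
\end{center}

\begin{theorem}
Let $M$ carry a curve structure. If $C_x$ has the property {\rm (N)} for all $x$ in an open subset of $M$, then the bisecant condition holds on $M$.
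\end{theorem}

\pf

By analytic continuation it suffices to check (\ref{bis}) for $x$ in the open subset and generic $p,q$. By (\ref{bracket}), the tensor
$$
\varphi=\xi\,\partial_{\eta^2}\xi-\eta\,\partial_{\xi^2}\eta
$$
belongs to $T_xM=H^0(L^2)^*$. It annihilates every product $s\tilde s$ of two linear forms which vanish at both $\xi$ and $\eta$. By (N), it annihilates $H^0(L^2(-2p-2q))$. The annihilator of this subspace is spanned by $\xi^2,\ \xi\xi',\ \eta^2,\ \eta\eta'$. Hence, for some constants $c_i$,
$$
\xi\,(\partial_{\eta^2}\xi+c_1\xi+c_2\xi')=\eta\,(\partial_{\xi^2}\eta+c_3\eta+c_4\eta').
$$
Factorisation in the symmetric algebra of $V$ is unique, and $\xi,\eta$ are not proportional. So the first bracket is a multiple of $\eta$, which is (\ref{bis}).

\medskip
To verify (N) we use the theorem of Green and Lazarsfeld \cite{GL}: {\it a very ample line bundle $A$ on a curve of genus $g$ is normally generated if}
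\begin{equation}
\deg A\geq 2g+1-2h^1(A)-\Cliff(C).
\label{GL}
\end{equation}
Recall that the gonality of $C$ is at least $\Cliff(C)+2$. The Clifford index is lower semicontinuous in families, and its generic (and largest) value is $[(g-1)/2]$.

\subsection{Canonical curves}

\begin{theorem}
Let $n=g\geq4$, and let $M$ carry a curve structure formed by canonical curves. Suppose that $\Cliff(C_x)\geq3$ for some $x$, or that the bisecant condition holds. Then either $C_x$ is constant and $M$ is open in an affine subspace of a suitable chart, or $M$ is locally $Sp(2g,\C)$-equivalent to an open piece of the Jacobian locus.
\end{theorem}

\pf

Let $\Cliff(C)\geq3$, and put $A=K(-p-q)$. The gonality is at least five, so $h^0(D)=1$ for every effective divisor $D$ of degree at most four. Hence $A$ is very ample and $h^1(A)=1$. Inequality (\ref{GL}) becomes $2g-4\geq2g-1-\Cliff(C)$, which is true. So (N) holds on an open set, and Theorem 2 gives the bisecant condition.

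Now apply Theorem 1. The bundle $L^2\otimes K^{-2}$ is trivial on each curve, so case (c) cannot occur. In case (b) the cover is trivial, and $H^1(\tilde C_x,\C)^-=H^1(C_x,\C)$. A scalar multiple of $\Phi$ gives the required element of $Sp(2g,\C)$.

\medskip
{\bf Remark.} A canonical curve of Clifford index at least three is projectively normal and is cut out, as a scheme, by its quadrics (Noether and Petri, see \cite{ACGH}). So, if every conormal space of $M$ is $I_2$ of such a curve, the curves automatically form a curve structure. The hypothesis is then a condition on the individual tangent spaces of $M$.

\subsection{Genus four, five and six}

The Jacobian locus satisfies the bisecant condition in every genus $g\geq 4$. This follows from (\ref{Rauch}), since two generic points of a curve are ramification points of a suitable function. For $g\leq6$ the condition cannot be dropped from Theorem 3, as the following examples show.

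For $g=4$, take any hypersurface of $\Lambda$ with a non-degenerate conormal quadric. Intersecting the quadrics with a fixed generic cubic gives, locally, a curve structure. For $g=5$, take any submanifold of codimension three whose conormal quadrics meet transversally. For $g=6$, let $\Sigma\subset\PP^5$ be a quintic del Pezzo surface. It lies on five independent quadrics, so $I_2(\Sigma)^\perp$ has dimension $16$. A generic hypersurface in this linear space has conormal spaces $I_2(\Sigma)+\C Q$. These are the quadrics through the canonical curves $\Sigma\cap\{Q=0\}$.

All three families depend on arbitrary functions. The submanifolds in the conclusion of Theorem 3 depend on finitely many constants.

\subsection{Prym-canonical curves}

Let $L=K\otimes\delta$, where $\delta$ has order two, and let $\Cliff(C)\geq5$, so that $g\geq11$. We check (N) for $A=L(-p-q)$.

Suppose that $\delta=\mathcal O(D'-D)$ with $D,D'$ effective, disjoint and of degree $k$. Then $2D\sim2D'$ gives a pencil of degree $2k$. The gonality is at least seven, so $k\geq4$. In particular $h^1(A)=0$, and (\ref{GL}) holds.

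If $A$ is not very ample, then $\delta=\mathcal O(D'-D)$ for effective divisors of degree four with $D\geq p+q$, and these must be disjoint. If this happens for generic $p,q$, then the fibre over $\delta$ of the difference map $C^{(4)}\times C^{(4)}\to{\rm Pic}^0C$ has dimension at least two. The kernel of the differential of this map at $(D,D')$ has dimension $h^0(D+D')-1$. So $h^0(D+D')\geq3$ for a divisor of degree eight, and $\Cliff(C)\leq4$, a contradiction.

Thus (N) holds. The bundle $\delta^2$ is trivial, so case (c) of Theorem 1 is again impossible. {\it A submanifold with a curve structure formed by such curves is either linear, or locally equivalent to the Prym locus of \'etale covers.}

\subsection{Curves of large degree}

If $\deg L\geq2g+3$, then $L(-p-q)$ has degree at least $2g+1$ and is normally generated \cite{Mumford}. So (N) holds, and case (b) of Theorem 1 gives the Prym loci of covers with at least ten branch points.

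For a rational normal curve in $\PP^{n-1}$, $n\geq4$, the section $\rho$ is a binary form of degree $2n+2$. {\it If it has distinct roots at one point of $M$, then $M$ is locally equivalent to the hyperelliptic locus of genus $n$.}

\section{Action of the monodromy group: algebraic families}

In this section we show that monodromy excludes cases (a) and (c) of Theorem 1, and makes $\Phi$ rational. We use a theorem of Deligne \cite[1.12--1.13]{Deligne}: {\it the complexification of a polarised variation of Hodge structure on a smooth quasi-projective variety is a direct sum of complex variations of Hodge structure whose underlying local systems are irreducible.}

\begin{theorem}
Let $\{A_x\}$ be an algebraic family of polarised abelian varieties of dimension $n\geq4$ over a smooth connected quasi-projective variety $X$, whose period map is an immersion. Let $C_x\subset\PP({\rm Lie}\,A_x)$ be a holomorphic family of curves over $X$. Suppose that it defines a curve structure with the bisecant condition on the local branches of the period map. Then case {\rm (b)} of Theorem 1 holds, and a multiple of $\Phi$ is an isomorphism of rational Hodge structures. In particular, each $A_x$ is isogenous to the Prym variety of $\tilde C_x\to C_x$, with proportional polarisations.
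\end{theorem}

\pf

We first show that the local system $H=H^1(A_x,\C)$ is irreducible. If not, Deligne's theorem gives a flat decomposition $H=H'\oplus H''$ into non-zero summands, compatible with the Hodge filtration. Write $F_x=F'\oplus F''$ and $V_x=V'\oplus V''$ accordingly. Every tangent vector, viewed as a map $F_x\to V_x$, sends $F'$ to $V'$ and $F''$ to $V''$.

Suppose that $0\neq s\in F'$. For generic $\xi\in\Gamma_x$ we have $s(\xi)\neq0$, and $\xi^2s=s(\xi)\xi$ lies in $V'$. Since the curve spans $V_x$, we get $V'=V_x$. In the same way, $F''\neq0$ implies $V''=V_x$. These conclusions cannot both hold, so we may assume that $F''=0$. Then $F'\neq0$, so $V''=0$, and $H''=0$. This is a contradiction.

The same argument applies to any connected finite \'etale cover of $X$. So no subgroup of finite index in $\pi_1(X)$ preserves a non-zero proper subspace of $H$.

The objects in Theorem 1 are canonical, and monodromy preserves $\Omega$. Hence they are defined globally on $X$. In case (a), the plane $\ell$ would be invariant under monodromy. In case (c), monodromy would permute a non-empty finite set of lines. Both are impossible, so case (b) holds.

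The curves $\tilde C_x$ now form a family over $X$, and $\Phi$ is an isomorphism between the complexifications of the rational local systems $H^1(A_x,\Q)$ and $H^1(\tilde C_x,\Q)^-$. By Schur's lemma, the space of morphisms between the complexifications is one-dimensional. This space is defined by linear equations with rational coefficients, so it is spanned by a rational morphism. Thus a non-zero multiple of $\Phi$ is rational.

This multiple maps $H^{1,0}$ to $H^{1,0}$, so it is an isomorphism of rational Hodge structures. It takes one polarisation to a rational multiple of the other, and the factor is positive by the Riemann inequality. This proves Theorem 4.

\medskip
Below, the period loci are understood as closed subvarieties of $\mathcal A_n$. Tangent spaces are computed on local lifts to the Siegel space, and `generic' refers to a non-empty Zariski open subset.

\begin{theorem}
Let $Z\subset\mathcal A_n$ be an irreducible closed algebraic subvariety.

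\noindent{\bf (i)} Let $n\geq7$. Then $Z$ is a Hecke translate of the Jacobian locus if and only if its generic conormal space is $I_2(C)$ for a canonical curve $C$ with $\Cliff(C)\geq3$.

\noindent{\bf (ii)} Let $n\geq10$. Then $Z$ is a Hecke translate of the Prym locus of \'etale covers if and only if its generic conormal space is $I_2(C)$ for a Prym-canonical curve $C$ with $\Cliff(C)\geq5$.

\noindent{\bf (iii)} Let $n\geq4$, and suppose that the rank one directions in the generic tangent space of $Z$ contain an irreducible curve spanning $\PP^{n-1}$. Then $\dim Z\geq2n-1$, with equality if and only if $Z$ is a Hecke translate of the hyperelliptic locus.
\end{theorem}

\pf

The three loci have the stated conormal spaces and dimensions \cite{CGGH,Beauville,OS}. These are preserved by $GSp(2n,\Q)^+$, which gives one implication in each statement.

In (iii), an irreducible curve of degree $d$ spanning $\PP^{n-1}$ imposes at least $n+\min(d,2n-3)$ conditions on quadrics, by Castelnuovo's argument \cite[Ch.~III]{ACGH}. This number is a lower bound for $\dim Z$, and $d\geq n-1$. So $\dim Z\geq2n-1$. In case of equality $d=n-1$, the curve is a rational normal curve, and the conormal space is $I_2(C)$.

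It remains to treat $Z$ whose generic conormal space is $I_2(C)$ for a curve of one of the three types. Pass to a smooth open subset of a component of the preimage of $Z$ in the moduli space with level three structure. The pairs $(x,C)$, with $C$ of the given type and $I_2(C)$ conormal at $x$, form a constructible subset of a relative Hilbert scheme. This subset dominates the base. Choosing a multisection and shrinking it, we obtain a smooth connected quasi-projective $X$, \'etale over the base, with an algebraic family of such curves.

The curves are projectively normal by \cite{ACGH,GL,Mumford}, and they have the property (N) by Sect. 3. So Theorems 2 and 4 apply. The cover $\tilde C_x\to C_x$ is trivial in (i), is the \'etale cover defined by $\delta$ in (ii), and is a hyperelliptic curve of genus $n$ in (iii).

In symplectic bases, the rational multiple of $\Phi$ is an element of $GSp(2n,\Q)^+$. By Theorem 1, it maps an open piece of a lift of $Z$ onto an open piece of a lift of the corresponding locus. So $Z$ shares an open piece with a Hecke translate of that locus. Both are irreducible algebraic varieties, and therefore they coincide.

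\section{Concluding remarks}

Several questions are not settled by the results above.

\noindent --- We have not classified the germs in case (c) of Theorem 1; we have only shown that they do not occur in algebraic families. We expect them to be period loci of generalised Prym varieties of singular covers.

\noindent --- The curves were assumed smooth and linearly normal. It is natural to ask whether Theorem 4 remains true for an arbitrary irreducible spanning curve of rank one directions.

\noindent --- Theorem 5 concerns families, and gives no test for an individual abelian variety. It would be interesting to write the first order condition as an explicit system of differential equations for the modular forms which vanish on the Jacobian locus.

\noindent --- For intermediate Jacobians of cubic threefolds the conormal quadrics are the partial derivatives of the cubic, and have no common zeros. Whether this locus is also determined by its tangent spaces lies outside the reach of the present method.

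\end{document}
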